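\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ant}{Ant}
\DeclareMathOperator{\ev}{ev}

\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[Almost Blaschke manifolds]{Almost Blaschke manifolds with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian manifold is diffeomorphic to a compact rank one symmetric space if its injectivity radius is close enough to its diameter, in terms of the dimension and a lower bound for the sectional curvature.
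Except possibly for the Cayley plane, the metric is also bi-Lipschitz close to the standard one.
The main step is to show that all geodesics are closed in the nonsmooth spaces that arise as limits of such manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A Blaschke manifold is a closed connected Riemannian manifold whose injectivity radius equals its diameter.
The basic examples are the compact rank one symmetric spaces, or CROSSes, namely $\mathbb S^n$, $\mathbb{RP}^n$, $\mathbb{CP}^m$, $\mathbb{HP}^m$, and $\mathbb{OP}^2$.
Every Blaschke manifold has a periodic geodesic flow and the cohomology ring of a CROSS (\cite[Chapters 5, 7]{Bes}).
The Blaschke conjecture asserts that it is isometric to a CROSS.
This was proved for spheres and real projective spaces by Green, Berger, Kazdan, Weinstein, and Yang (see \cite{Bes}, \cite{Mc}), and in general in the recent preprint \cite{O}.

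Much less is known if the injectivity radius is only close to the diameter.
The problem of showing that such a manifold still has the topology of a CROSS goes back to Weinstein and was studied by Durumeric \cite{D}.
Under a lower curvature bound, he proved that the fundamental group has order at most two, and that the manifold is homotopy equivalent to $\mathbb{RP}^n$ if it is not simply connected.
The results known to us in the simply connected case need positive curvature.
The main examples are the theorems of Berger \cite{Ber} and Abresch and Meyer (see \cite{AM}) on pinching below $1/4$.

We solve the problem, up to diffeomorphism, for an arbitrary lower curvature bound.

\begin{thm}\label{thm:diff}
For any $n\ge2$ and $\kappa\ge0$ there exists $\varepsilon>0$ with the following property.
If a closed connected Riemannian $n$-manifold $M$ satisfies
\begin{equation}\tag{B}\label{eq:B}
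\sec M\cdot(\diam M)^2\ge-\kappa,\qquad\inj M\ge(1-\varepsilon)\diam M,
\end{equation}
then $M$ is diffeomorphic to a CROSS.
\end{thm}

No upper curvature bound is assumed.
With one possible exception, the metric is stable as well.

\begin{thm}\label{thm:lip}
For any $n\ge2$, $\kappa\ge0$, and $\delta>0$ there exists $\varepsilon>0$ with the following property.
If $M$ satisfies \eqref{eq:B} and is not diffeomorphic to $\mathbb{OP}^2$, then there is a $(1+\delta)$-bi-Lipschitz diffeomorphism from $M$ to a CROSS of the same diameter.
\end{thm}

The next statement is a version of Berger's horseshoe inequality (see \cite{AM}) without positive curvature.
It includes the Cayley case.

\begin{thm}\label{thm:horse}
For any $n\ge2$, $\kappa\ge0$, and $\delta>0$ there exists $\varepsilon>0$ such that if $M$ satisfies \eqref{eq:B}, then the endpoints of any geodesic of length $2\diam M$ are at distance less than $\delta\diam M$.
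\end{thm}

These theorems do not follow from the smooth theory by compactness.
A sequence of manifolds satisfying \eqref{eq:B} with $\varepsilon\to0$ subconverges, after rescaling, to a space $X$ whose metric tensor and geodesic flow are only known to be Lipschitz.
At this regularity the classical proof that geodesics close up breaks down.
A cut locus could a priori be a manifold with boundary, just as a segment in the plane has $C^{1,1}$ parallel curves.
We exclude this in Theorem \ref{thm:closed}, which is the main new step.
A boundary would make the geodesic flow nondifferentiable along a Lipschitz hypersurface of the cotangent bundle.
However, a variational argument shows that differentiability in the directions tangent to a hypersurface forces linearity in all directions, on a time interval just long enough to give a contradiction (Proposition \ref{prop:lin}).

\begin{rem}\label{rem:credit}
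Once the geodesics are closed, we compare two bounds for the volume of $X$, as in the smooth case.
Here we borrow heavily from earlier work.
The lower bound uses the comparison of Jacobi determinants from \cite{O}, which extends that of Berger and Kazdan \cite[Appendices D, E]{Bes}.
For smooth metrics the upper bound is due to Weinstein \cite{W}, Yang \cite{Y1}, \cite{Y2}, Reznikov \cite{R}, and \cite{O}.
In the quaternionic case we follow the plan of \cite{O}: a formula for the Pontryagin class, the signature theorem, and the determinant of a middle-dimensional pairing.
Since those results are stated for smooth metrics, we prove everything that we need.
In particular, we replace the negative bundle of Morse theory by a computation in a compact space of loops (Subsection \ref{sec:loop}).
\end{rem}

We do not obtain the upper volume bound in the Cayley case, where we find the diffeomorphism type from a theorem of Kramer and Stolz \cite{KS} instead.
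Thus the following remains open.

\begin{ques}
Does Theorem \ref{thm:lip} hold for $\mathbb{OP}^2$?
\end{ques}

\step{Organization}
Section \ref{sec:pre} describes the limit space and recalls two facts about sets of positive reach.
In Section \ref{sec:closed} we prove that its geodesics are closed and determine its cohomology.
Sections \ref{sec:pont} and \ref{sec:vol} deal with its Pontryagin classes and the upper volume bound.
In Section \ref{sec:rig} we establish the lower bound and prove Theorems \ref{thm:diff}, \ref{thm:lip}, and \ref{thm:horse}.

\section{Preliminaries}\label{sec:pre}

We write $|xy|$ for distance and set $D=\pi/2$.
The letter $C$ stands for various positive constants.
Differences of points or covectors are taken in charts.

\subsection{Limit spaces}\label{sec:lim}

Let $M_i$ be closed connected Riemannian $n$-manifolds, $n\ge2$, with
\begin{equation}\label{eq:seq}
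\sec M_i\ge-\kappa,\qquad\inj M_i=D,\qquad\diam M_i\to D.
\end{equation}
Fix $\eta>0$ and a unit speed geodesic $\gamma$ in $M_i$.
For $0\le t\le D-\eta$, let $U(t)$ be the Hessian of $|\gamma(-\eta/2)\,\cdot|$ on $\gamma'(t)^\perp$.
Hessian comparison gives $U\le C$.
It also gives $U\ge-C$, because $|\gamma(-\eta/2)\,\cdot|+|\gamma(t+\eta/4)\,\cdot|$ has a minimum at $\gamma(t)$.
In a parallel frame let $B'=UB$ and $B(0)=I$.
Then $B$ and $B^{-1}$ are uniformly Lipschitz, and the normal Jacobi fields are
\begin{equation}\label{eq:jac}
J(t)=B(t)\Big(a+\int_0^t(B^TB)^{-1}b\Big),\qquad J'=UJ+B^{-T}b.
\end{equation}
Hence the geodesic flows are uniformly Lipschitz on bounded time intervals.
Moreover, the Jacobi tensor $Y$ with $Y(0)=0$ and $Y'(0)=I$ satisfies
\begin{equation}\label{eq:Y}
Y(t)=tI+O(t^2),\qquad Y'(t)=I+O(t),\qquad\|Y(t)^{-1}\|\le C/t.
\end{equation}

The Hessian bound shows that distance coordinates are defined on balls of uniform size and have bounded Christoffel symbols.
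By the convergence theorem (\cite[Theorem 11.3.6]{P} and its proof), these charts subconverge to a $C^{1,1}$ atlas on a closed manifold $X$ with a Lipschitz metric tensor $g$ and diameter $D$.
For large $i$ there are $C^1$ diffeomorphisms $M_i\to X$ with bi-Lipschitz constants tending to $1$.
We fix this space $X$ for the rest of the paper.

Passing to a further subsequence, the geodesic flows converge to a locally Lipschitz flow $\phi_t$ on $T^*X$.
It preserves the norm and satisfies $\phi_t(r\xi)=r\phi_{rt}(\xi)$.
The base point $\gamma_\xi(t)$ of $\phi_t\xi$ has velocity $g^{-1}\phi_t\xi$.
Let $SX$ be the unit cotangent bundle and $\alpha$ the canonical $1$-form.
The following properties hold on $M_i$ with uniform constants, by \eqref{eq:jac}, \eqref{eq:Y}, and the lower curvature bound.
They therefore hold on $X$.

\begin{enumerate}
\item[(X1)]
We have $\phi_t^*\alpha=\alpha+t\,d(|\xi|^2/2)$ along every Lipschitz curve.
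The differential of $\phi_t$ is symplectic almost everywhere, and $\phi_t$ preserves the Liouville measure of $SX$.
\item[(X2)]
The map $\xi\mapsto(\gamma_\xi(0),\gamma_\xi(1))$ is a locally bi-Lipschitz homeomorphism from $\{|\xi|<D\}$ onto $\{(x,y):|xy|<D\}$, and $|xy|=|\xi|$.
On this set $|xy|^2/2$ is locally $C^{1,1}$, with differential $(-\xi,\phi_1\xi)$.
\item[(X3)]
In charts, for $y$ near $x$, the Hessian of $|x\,\cdot|^2/2$ at $y$ is $g(y)+O(|xy|)$ almost everywhere.
For bounded $\xi,\zeta\in T_x^*X$ and small $t$,
\[\gamma_\xi(t)-\gamma_\zeta(t)=t\,g(x)^{-1}(\xi-\zeta)+O(t^2|\xi-\zeta|).\]
\item[(X4)]
In charts, $|xy|$ is locally semiconcave off the diagonal of $X\times X$.
\end{enumerate}
By (X2), every shortest path is of the form $\gamma_\xi$.
It is unique and depends continuously on its endpoints if its length is less than $D$.
Every $\gamma_v$ with $v\in SX$ is minimizing on $[0,D]$.

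\subsection{Sets of positive reach}\label{sec:reach}

A closed subset $A$ of a $C^{1,1}$ manifold has \textit{positive reach} if, locally in charts, points near $A$ have a unique nearest point in $A$.
This does not depend on the charts.
The tangent cone $T_aA$ is then convex, and is polar to the \textit{normal cone}
\[N_aA=\{\nu:\nu(b-a)\le o(|b-a|)\text{ as }A\ni b\to a\}.\]
See \cite[Section 4]{Fed}.
The dimension of $A$ is the largest dimension of its tangent cones.

\begin{thm}[{\cite[Theorems 1.1, 1.2]{L}}]\label{thm:reach}
Let $A$ be a compact connected set of positive reach and dimension $l$.
\begin{enumerate}
\item If $\dim T_aA=l$, then in some $C^{1,1}$ chart around $a$ the set $A$ coincides with a convex body in $\mathbb R^l\times\{0\}$.
\item If $A$ is not a $C^{1,1}$ submanifold without boundary, then some $T_aA$ is an $l$-dimensional half-space.
\end{enumerate}
\end{thm}

\section{Closed geodesics}\label{sec:closed}

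In this section we study the set of antipodal pairs
\[A=\{(x,y)\in X\times X:|xy|=D\}.\]
It is the image of the Lipschitz map $\psi:SX\to X\times X$ given by $\psi(v)=(\gamma_v(0),\gamma_v(D))$.
In particular it is connected.

\begin{thm}\label{thm:closed}
The set $A$ is a closed $C^{1,1}$ submanifold, $\psi:SX\to A$ is its unit normal bundle, and $\phi_\pi$ is the identity on $SX$.
\end{thm}

\subsection{Variation fields}\label{sec:var}

Let $v\in SX$ and $\gamma=\gamma_v$.
A \textit{variation field} along $\gamma$ is a locally uniform limit
\[J(t)=\lim_{j\to\infty}r_j^{-1}\big(\gamma_{\xi_j}(t)-\gamma(t)\big),\qquad r_j\to0,\quad|\xi_j-v|=O(r_j).\]
These difference quotients are locally uniformly Lipschitz in $t$, so a subsequence always converges.
By (X2), $\langle J,\gamma'\rangle$ is an affine function, and it is constant if and only if $|\xi_j|=1+o(r_j)$.
Also by (X2), the values $J(t)$ and $J(t')$ can be prescribed arbitrarily when $0<|t-t'|<D$.
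There is no Jacobi equation on $X$, and the sum of two variation fields need not a priori be one.

\begin{prop}\label{prop:lin}
Let $\sigma$ be a bi-Lipschitz map from a neighborhood of $0\in\mathbb R^{2n-1}$ into $T^*X$ with $\sigma(0)=v$.
Suppose that $\phi_t\circ\sigma$ is differentiable at $0$ for all $t$ in a dense set $\mathcal T\subset\mathbb R$.
Then there exists $s$ such that the restrictions of the variation fields to $[s,s+D]$ form a vector space.
\end{prop}

\begin{proof}
Set $F_t(w)=\gamma_{\sigma(w)}(t)$.
The Lipschitz constant of $F_t-F_{t'}$ is $O(|t-t'|)$.
Thus every $F_t$ is differentiable at $0$, and $dF_t$ is Lipschitz in $t$.
If $0<|t-t'|<D$, then $dF_t\oplus dF_{t'}$ is injective by (X2).
Since $2n-1>2(n-1)$, one of the two summands has rank $n$.
Hence there is an interval $I=(s,s+D)$ on which $dF_t$ is surjective.

We first construct a solution of the Hamilton--Jacobi equation whose characteristics are differentiable at $\gamma$.
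Fix $t_0\in I\cap\mathcal T$.
Shift time so that $t_0=0$, and take a chart centered at $\gamma(0)$, with cotangent coordinates $(q,p)$.
The image of the differential of $\phi_{t_0}\circ\sigma$ is a hyperplane $\{a\cdot q=b\cdot p\}$, and $b\neq0$ because $dF_{t_0}$ is surjective.
Choose a symmetric matrix $Q$ with $Qb=a$ and $\|Q\|\le3|a|/|b|$.
Its graph lies in the hyperplane.
Note that $|a|/|b|$ stays bounded as $t_0$ ranges over a compact subset of $I$.

Let $f$ be a quadratic polynomial with Hessian $Q$ such that $df(0)$ is dual to $\gamma'(0)$, and put $\Phi_t(x)=\gamma_{df(x)}(t)$.
There is a linear map $w$ such that $df(x)$ is within $o(|x|)$ of $\phi_{t_0}\sigma(w(x))$.
As the flow is Lipschitz, $\Phi_t$ is differentiable at $0$, with differential $B(t)=dF_t\circ w$.
The map $\Phi_t-\mathrm{id}$ has Lipschitz constant $O(t)$, so $\Phi_t$ is a bi-Lipschitz open embedding near $0$ for $0\le t\le\eta$.
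Here $\eta\in(0,D/2)$ can be chosen uniformly for $t_0$ in a compact subset of $I$.
Define
\[u_t(\Phi_t(x))=f(x)+t|df(x)|^2/2.\]
By (X1), $du_t(\Phi_t(x))=\phi_t(df(x))$.
Hence the functions $u_t$ are uniformly $C^{1,1}$.

For small $h>0$, $x$ close to $\gamma(t)$, and $y$ close to $\gamma(t+h)$, consider
\[E_t(x,y)=\frac{|xy|^2}{2h}+u_t(x)-u_{t+h}(y).\]
As a function of $x$, it vanishes together with its differential at $x_0=\Phi_t\Phi_{t+h}^{-1}(y)$.
By (X3), its Hessian is $h^{-1}(g(\gamma(t))+O(h))$.
Therefore
\begin{equation}\label{eq:exc}
E_t(x,y)=(1+O(h))\frac{|x-x_0|^2}{2h},
\end{equation}
where the norm is that of $g(\gamma(t))$.

Now let $J=B\zeta$ be a variation field, defined by $\xi_j$ and $r_j$.
Let $\tilde\zeta:[0,\eta]\to\mathbb R^n$ be any Lipschitz path with the same endpoints as $\zeta$.
Divide $[0,\eta]$ by the points $t_l=lh$.
The chain $x_l=\gamma_{\xi_j}(t_l)$ minimizes $\sum|x_lx_{l+1}|^2$ among chains with the same ends.
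It also minimizes $\sum E_{t_l}(x_l,x_{l+1})$, since the terms $u_{t_l}$ telescope.
Compare it with the chain whose interior vertices are $\Phi_{t_l}(r_j\tilde\zeta(t_l))$.
Using \eqref{eq:exc}, dividing by $r_j^2$, and letting $j\to\infty$, we get
\[\sum_l\frac{|B(t_l)(\zeta(t_{l+1})-\zeta(t_l))|^2}h\le(1+O(h))\sum_l\frac{|B(t_l)(\tilde\zeta(t_{l+1})-\tilde\zeta(t_l))|^2}h.\]
Letting $h\to0$ shows that $\zeta$ minimizes $\int_0^\eta|B\zeta'|^2$.
Thus $B^TgB\zeta'$ is constant.

It follows that on $[t_0,t_0+\eta]$ a variation field is a linear function of its values at any two times.
The interiors of these intervals cover $I$.
Hence $J|_I$ is a linear function of the values of $J$ at two fixed nearby times.
These values are arbitrary, and the claim follows by continuity.
\end{proof}

\subsection{Antipodal pairs}\label{sec:ant}

For $v\in SX$ let $\nu_v=(v,-\phi_Dv)$, a covector of $X\times X$ at $\psi(v)$.
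For $r>0$ we set $\psi(rv)=\psi(v)$ and $\nu_{rv}=r\nu_v$.

\begin{lem}\label{lem:nor}
The set $A$ has positive reach.
The map $\xi\mapsto\nu_\xi$ is a locally bi-Lipschitz bijection from the nonzero covectors of $X$ onto the nonzero normal covectors of $A$.
Moreover, $v\in SX$ satisfies $\phi_\pi v=v$ if and only if $-\nu_v$ is normal to $A$.
\end{lem}

\begin{proof}
The function $h(x,y)=D-|xy|$ is $\sqrt2$ times the distance to $A$ in the product metric.
One inequality is the triangle inequality, and the other follows by extending the shortest path from $x$ to $y$ equally at both ends.
By (X4), $h$ is semiconvex near $A$.
Its subdifferential at $a\in A$ is
\[\partial h(a)=\{\nu\in N_aA:|\nu|\le\sqrt2\}.\]
Indeed, the inclusion $\subset$ is clear.
If $\nu$ belongs to the right-hand side and $b\in A$ is nearest to $z$, then $\nu(z-a)=\nu(z-b)+\nu(b-a)\le h(z)+o(|z-a|)$.
Semiconvexity now yields
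\begin{equation}\label{eq:reach}
\nu(b-a)\le C|\nu||b-a|^2\qquad(a,b\in A,\ \nu\in N_aA).
\end{equation}
This implies that nearest points in a chart are unique near $A$.

The set $\partial h(a)$ is also the convex hull of the limits at $a$ of differentials of $h$.
By (X2), these limits are the $\nu_v$ with $v\in SX$ and $\psi(v)=a$, and possibly $0$.
Since $|\nu_v|=\sqrt2$ and the norm is strictly convex, the $\nu_v$ are exactly the normal covectors of norm $\sqrt2$.
The inverse of $\xi\mapsto\nu_\xi$ is the projection to the first component.
Finally, $-\nu_v$ is normal if and only if it equals $\nu_{-v}$, that is, $\phi_Dv=\phi_{-D}v$.
\end{proof}

Let $2n-k$ be the dimension of $A$, and let $A^\circ$ be the set of points where $T_aA$ is a vector space of this dimension.
By Theorem \ref{thm:reach}(1), $A^\circ$ is open in $A$ and is a $C^{1,1}$ submanifold.
Let $\Omega$ be the open cone of nonzero covectors $\xi$ with $\psi(\xi)\in A^\circ$.
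We call $\Omega$ \textit{thick} at $\xi\neq0$ if there are $c>0$, $r_j\to0$, and balls of radius $cr_j$ in $\Omega$ whose centers are at distance $O(r_j)$ from $\xi$.

\begin{lem}\label{lem:thick}
Suppose that $\Omega$ is thick at $\xi$.
Then the subsequential limits of $r_j^{-1}(\psi(\zeta_j)-\psi(\xi))$, where $|\zeta_j-\xi|=O(r_j)$, span a space of dimension $2n-k$.
\end{lem}

\begin{proof}
We work in charts.
By \eqref{eq:reach}, the second fundamental form of $A^\circ$ is uniformly bounded almost everywhere.
Thus its tangent planes turn at a bounded rate along unit speed paths in $A^\circ$.
By Lemma \ref{lem:nor}, short paths of this kind lift through $\psi$ to paths of bounded speed, with any given initial point near $\xi$.

Let $B(\zeta,r)\subset\Omega$ be a small ball near $\xi$, and let $\Pi$ be the orthogonal projection to $T_{\psi(\zeta)}A$.
Lift a segment issuing from $\Pi\psi(\zeta)$ first to $A^\circ$ and then to $\Omega$.
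The lift can be continued as long as it stays in $B(\zeta,r)$.
Hence $\Pi\psi(B(\zeta,r))$ contains a $(2n-k)$-dimensional ball of radius $r/C$.
Apply this to the balls in the definition of thickness, rescale, and pass to a limit.
This shows that the span has dimension at least $2n-k$.
The opposite inequality holds because the limits lie in $T_{\psi(\xi)}A$.
\end{proof}

\begin{lem}\label{lem:inv}
The set $\Omega$ is invariant under the flow.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the interior of the cone over $\{v\in SX:\phi_\pi v=v\}$, without the zero section.
The flow preserves each component of $\mathcal P$, and $\Omega\subset\mathcal P$ by Lemma \ref{lem:nor}.
So it is enough to prove that $\Omega$ is closed in $\mathcal P$.

If not, there is a coordinate ball in $\Omega$ whose boundary contains a point $\xi\in\mathcal P\setminus\Omega$.
Put $a=\psi(\xi)$.
As $\Omega$ is thick at $\xi$, we have $\dim T_aA=2n-k$.
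As $\xi\in\mathcal P$, the subspace $N_aA\cap-N_aA$ contains a neighborhood of $\nu_\xi$ in the convex cone $N_aA$.
Thus $N_aA$ is a vector space, and so is $T_aA$.
This means that $\xi\in\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
By Lemma \ref{lem:nor}, we only have to show that $A$ is a submanifold.
Suppose it is not.
By Theorem \ref{thm:reach}, in some chart $A$ coincides with a convex body $K\subset\mathbb R^{2n-k}\times\{0\}$ near a boundary point of $K$.
Here $k\ge1$, since every point of $A$ has a nonzero normal.
Consider the pairs $(a,\nu)$ with $a\in\partial K$ and $0\neq\nu\in\{0\}\times\mathbb R^k$.
By Lemma \ref{lem:nor}, they correspond to a cone $\Sigma\subset T^*X$ that is locally bi-Lipschitz to $\mathbb R^{2n-1}$.
This cone is disjoint from $\Omega$.
Since $K$ is a convex body, $\Omega$ is thick at every point of $\Sigma$.

By Rademacher's theorem and homogeneity, Proposition \ref{prop:lin} applies at some unit covector $v\in\Sigma$.
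Let $s$ be as in that proposition and put $a=\psi(\phi_sv)$.
The pairs $(J(s),J(s+D))$, where $J$ is a variation field with $\langle J,\gamma_v'\rangle$ constant, form a vector space contained in $T_aA$.
By Lemma \ref{lem:inv}, $\Omega$ is thick at $\phi_sv$.
By Lemma \ref{lem:thick}, this vector space has dimension $2n-k$.
Hence $\phi_sv\in\Omega$, and so $v\in\Omega$.
This contradicts $v\in\Sigma$.
\end{proof}

\subsection{Topology}\label{sec:top}

Let $E$ be the normal bundle of $A$, which has rank $k$.
Both components of a nonzero normal covector are nonzero.
So $1\le k\le n$, and the two projections $A\to X$ are submersions.
The fiber $\Ant(x)=\{y:|xy|=D\}$ is a closed submanifold of $X$ whose normal bundle is the restriction of $E$.

\begin{cor}\label{cor:top}
One of the following holds.
\begin{enumerate}
\item $k=n$ and $X$ is homeomorphic to $\mathbb S^n$.
\item $k=1$, $X$ is homeomorphic to $\mathbb{RP}^n$, and the closed geodesics of length $\pi$ are not contractible.
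\item $X$ and $\Ant(x)$ are simply connected, $n=km$ with $m\ge2$, and
\[H^*(X;\mathbb Z)=\mathbb Z[u]/(u^{m+1}),\qquad H^*(\Ant(x);\mathbb Z)=\mathbb Z[u]/(u^m),\]
where $\deg u=k$.
Moreover, $k\in\{2,4\}$ or $(k,m)=(8,2)$.
\end{enumerate}
\end{cor}

\begin{proof}
The space $X$ is obtained by attaching an $n$-cell to $\Ant(x)$ along the $\mathbb S^{k-1}$-bundle $S_xX\to\Ant(x)$, whose fibers are great spheres.
This gives (1) and (2).
If $1<k<n$, the homotopy and Gysin sequences of this bundle give the statements on $\Ant(x)$, and Poincar\'e duality gives the ring of $X$.
The restrictions on $k$ follow from \cite{Ad} and \cite[Corollary 4L.10]{H}.
\end{proof}

We say that $X$ has \textit{Cayley type} if $(k,m)=(8,2)$.
In case (3), the shortest paths between two antipodal points $x,y$ form a $k$-sphere, which we call a \textit{line}.
It meets $\Ant(x)$ transversally at $y$ and nowhere else.
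Hence $u$ evaluates to $\pm1$ on every line.

\section{Pontryagin classes}\label{sec:pont}

In this section we assume case (3) of Corollary \ref{cor:top} with $k=4$ or $8$.
Let $h_j(a,b)=\sum_{i=0}^ja^ib^{j-i}$.
Denote by $u,v\in H^k(A)$ the pullbacks of the generator from the two factors.
The class of the diagonal vanishes on $A$, so the Leray--Hirsch theorem gives
\[H^*(A)=H^*(X)[v]/(h_m(u,v)).\]
The kernel of $H^k(A)\to H^k(SX)$ is generated by $u-v$, which is therefore the Euler class of $E$ up to sign.
Since $E$ is invariant under the exchange of factors, its total Pontryagin class is
\[P(u,v)=1+\lambda(u+v)+(u-v)^2\]
for some integer $\lambda$.
We choose the sign of $u$ so that $\lambda\ge0$.
The idea of the next two proofs is taken from \cite{O}.

\begin{lem}\label{lem:pont}
We have $p(X)=(1+\lambda u+u^2)^{m+1}/(1+2\lambda u)$.
\end{lem}

\begin{proof}
Consider the manifold of triples $(x,y_1,y_2)$ with $y_1,y_2\in\Ant(x)$, with its classes $u,v_1,v_2$.
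Regard $E_{(x,y_i)}$ as a subspace of $T_x^*X$.
If $y_1\neq y_2$, these two subspaces meet only at zero, and their sum has a complement of rank $k(m-2)$.
Thus the terms of polynomial degree greater than $2m-4$ in
\[\frac{p(X)}{P(u,v_1)P(u,v_2)}\]
vanish outside $\{y_1=y_2\}$.
Consequently they are annihilated by $v_1-v_2$.
Multiplying by $(v_1-v_2)^2$ and integrating over $\Ant(x)\times\Ant(x)$, we find that $p(X)\,W(u)$ has no terms of positive degree, where $W(u)$ is the fiber integral of $(v_1-v_2)^2/P(u,v_1)P(u,v_2)$.

To compute $W$, treat $u$ as a small generic complex number and reduce modulo $u^{m+1}$ at the end.
The fiber integral of $f(v)$ is the sum of the residues of $f(v)/h_m(u,v)$ at the zeros of $h_m(u,\cdot)$.
For $f=v^j/P$ with $j\le2$ there is no residue at infinity, so we may use instead the zeros $v_\pm$ of $P(u,\cdot)$.
The result is
\[W(u)=\frac{-2}{h_m(u,v_+)h_m(u,v_-)}.\]
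Since $(v-u)h_m(u,v)=v^{m+1}-u^{m+1}$, the denominator is congruent to $P(u,0)^{m+1}/P(u,u)$.
\end{proof}

\begin{prop}\label{prop:lambda}
If $k=4$, then $\lambda=2$.
If $k=8$, then $p_2(X)=6u$.
\end{prop}

\begin{proof}
For $m=2$ we have $p(X)=1+\lambda u+(\lambda^2+3)u^2$.
The signature theorem reads $7(\lambda^2+3)-\lambda^2=45$ if $k=4$, and $381(\lambda^2+3)-19\lambda^2=14175$ if $k=8$.
This gives $\lambda=2$ and $\lambda=6$, respectively.

Let $k=4$ and $m\ge3$.
The bundle $E$ has Euler number $\pm1$ on a generator of $\pi_4(\Ant(x))$, so $\lambda\equiv2\pmod4$.
Suppose that $\lambda\ge6$.
Let $N\ge4$ be the even one of $m$ and $m+1$.
One of the manifolds $\Ant(x)$ and $X$ has dimension $4(N-1)$, no middle cohomology, and Pontryagin class $(1+\lambda u+u^2)^N/(1+2\lambda u)$.
Substitute $u=z^2/2\lambda$, and define $a>b>0$ by $a^2+b^2=1/2$ and $ab=1/2\lambda$.
The signature theorem then says that $G(z)^N\tanh z$ has residue zero at the origin, where
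\[G(z)=\coth az\,\coth bz.\]
Its only other poles in the rectangle $\{|\operatorname{Re}z|\le2\pi,\ |\operatorname{Im}z|\le\pi\}$ are $\pm\pi i/2$, each with residue $G(\pi i/2)^N$.
Put $r(z)=|G(z)/G(\pi i/2)|$.
Integrating over the boundary of the rectangle, we obtain
\begin{equation}\label{eq:cont}
1\le\int_0^2r(\pi s+\pi i)^N\tanh\pi s\,ds+\max_{|t|\le\pi}r(2\pi+ti)^N\coth2\pi.
\end{equation}

Since $\lambda\ge6$, we have $0.69<a<1/\sqrt2$ and $b<0.12$.
Therefore
\[\tan^2(\pi a/2)<4.08,\qquad\cos2\pi a<-1/4,\qquad\tau:=\tan(\pi b/2)<1/5.\]
We use the identities
\[|\coth(x+iy)|^2=\frac{\cosh2x+\cos2y}{\cosh2x-\cos2y}=1+\frac{\cos2y}{\sinh^2x+\sin^2y}.\]
Let $z=\pi s+\pi i$ with $s\ge0$.
Then $|\coth az|^2\le1$, and $|\coth az|^2\le19/21$ if $s\le1/2$.
From $\sinh\pi bs\ge s\sin\pi b$ and $\sin\pi b=2\tau/(1+\tau^2)$ we get
\[r(z)^2\le1.02\,|\coth az|^2\Big(4\tau^2+\frac{1-5\tau^2}{1+s^2}\Big).\]
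Thus $r\le1$ for $s\le1/2$, and $r^2\le1.02\,(0.16+0.8/(1+s^2))<1$ for $s\ge1/2$.
On the vertical side,
\[r^2\le4.08\coth^2(2\pi a)\Big(\tau^2+\frac{(1+\tau^2)^2}{16}\Big)<0.44.\]
As $N\ge4$, the right-hand side of \eqref{eq:cont} is at most
\[\frac{\log\cosh(\pi/2)}\pi+1.02^2\int_{1/2}^2\Big(0.16+\frac{0.8}{1+s^2}\Big)^2ds+0.44^2\coth2\pi.\]
These three terms are less than $0.30$, $0.43$, and $0.20$.
This is a contradiction.
\end{proof}

\section{Volume}\label{sec:vol}

The CROSS with the same $n$ and $k$ as $X$ and with diameter $D$ has polar volume density and volume
\[w(t)=|\sin t|^{n-k}\Big|\frac{\sin2t}2\Big|^{k-1},\qquad V_0=\vol\mathbb S^{n-1}\int_0^Dw(t)\,dt.\]
This section is devoted to the following bound.

\begin{prop}\label{prop:up}
If $X$ is not of Cayley type, then $\vol X\le V_0$.
\end{prop}

\subsection{The space of geodesics}\label{sec:geod}

If $k=1$, we replace $X$ in this subsection by its double cover scaled by $1/2$.
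Then $X$ is simply connected, and the flow is a free Lipschitz action of $\mathbb T=\mathbb R/\pi\mathbb Z$ on $SX$.
The quotient $\mathcal G$ is a closed orientable Lipschitz manifold of dimension $2n-2$.
Its charts are given by the covectors based on a small transversal hypersurface.
Let $R=H^*(\mathcal G;\mathbb Z)$, and let $e\in R^2$ be the Euler class.

By (X1), $\alpha/\pi$ is a connection form on $SX\to\mathcal G$.
The theorems of Stokes and de Rham hold on Lipschitz manifolds for bounded forms with bounded differential (see \cite{GKS}).
Computing the integral of $\alpha\wedge(d\alpha)^{n-1}$ in two ways, we obtain Weinstein's formula \cite{W}:
\begin{equation}\label{eq:wein}
(n-1)!\,\vol\mathbb S^{n-1}\vol X=\pi^n\Big|\int_{\mathcal G}e^{n-1}\Big|.
\end{equation}
Recall that $\vol\mathbb{CP}^m=\pi^m/m!$ and $\vol\mathbb{HP}^m=\pi^{2m}/(2m+1)!$.
Hence Proposition \ref{prop:up} amounts to bounding $|\int e^{n-1}|$ by
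\begin{equation}\label{eq:model}
2,\qquad\binom{2m}m,\qquad\frac1{2m+1}\binom{4m}{2m}
\end{equation}
in the spherical, complex, and quaternionic cases, respectively.

Suppose that $n$ is even, and set $m=1$ in the spherical case.
In degrees less than $n$ the cohomology of $SX$ is that of $X$, and $H^n(SX)=\mathbb Z/(m+1)$.
The Gysin sequence shows that $R^j=0$ for odd $j<n$, and that
\[0\to R^{j-2}\xrightarrow{e}R^j\to H^j(SX)\to0\]
is exact for even $j\le n$.
Thus in degrees less than $n$ the monomials in $e$ and, if $m\ge2$, a lift of $u$ form a basis of $R$.
By Poincar\'e duality, $R$ is torsion-free and vanishes in odd degrees.
Since $eR^{n-2}$ has index $m+1$ in $R^n$,
\begin{equation}\label{eq:det}
\text{the form }(a,b)\mapsto\int_{\mathcal G}eab\text{ on }R^{n-2}\text{ has determinant }\pm(m+1).
\end{equation}
For $m=1$ this is the desired bound.

Suppose that $n$ is odd, so that $X$ is a sphere (cf.\ \cite{Y1}).
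Then $R^{n-1}$ has a basis $e^{(n-1)/2},c$, where $c$ evaluates to $1$ on the sphere $S_xX\subset\mathcal G$.
As $e$ vanishes on $S_xX$, the class of this sphere is the second vector of the dual basis.
The intersection form is unimodular of rank two, so the self-intersection number of $S_xX$ is $\pm\int e^{n-1}$.
For $y\neq x$ near $x$, the spheres $S_xX$ and $S_yX$ meet in exactly two points.
They do so topologically transversally, by (X2).
Hence $|\int e^{n-1}|\le2$.

This proves Proposition \ref{prop:up} for $k=1$ and $k=n$.

\subsection{Loops}\label{sec:loop}

From now until the end of the section, $k\in\{2,4\}$ and $m\ge2$.
We use Alexander--Spanier cohomology (\cite[Chapter 6]{Sp}) and write $H_{\mathbb T}^*$ for its Borel equivariant version.
Let $\Lambda$ be the compact $\mathbb T$-space of $1$-Lipschitz maps $\mathbb T\to X$.
It contains $X$ as the constant loops and $SX$ as the unit speed closed geodesics.
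Let $\ev(c)=c(0)$.

\begin{lem}\label{lem:ret}
The space $\Lambda\setminus SX$ deformation retracts to $X$.
\end{lem}

\begin{proof}
To straighten a loop on an arc $[a,b]$ means to replace its restriction to $[a,t]$ by the constant speed shortest path, as $t$ runs from $a$ to $b$.
Straighten successively on the four arcs $[j\pi/4,j\pi/4+3\pi/8]$.
If the length is $\pi$ at some moment, the loop has not changed up to that moment.
So this deformation preserves $\Lambda\setminus SX$ and moves it into the loops of length less than $\pi$.
Such a loop stays at distance less than $D$ from its base point, and straightening it on $[0,\pi]$ makes it constant.
\end{proof}

Let $\mathcal B=\{c\in\Lambda:(c(0),c(D))\in A\}$.
Recording the initial covectors of the two halves at $c(0)$ identifies $\mathcal B$ with $SX\times_ASX$, and $SX\subset\Lambda$ with the antidiagonal.
The normal bundle $F$ of $SX$ in $\mathcal B$ satisfies $F\oplus\mathbb R\cong\psi^*E$.

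\begin{lem}\label{lem:thom}
With any coefficients, the restriction $H^*(\Lambda,\Lambda\setminus SX)\to H^*(\mathcal B,\mathcal B\setminus SX)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\Lambda'$ be the set of loops with $c(-t)=c(t)$.
It deformation retracts to $X$, so $\Lambda'\to\Lambda\setminus SX$ is a homotopy equivalence.
The diagonal $\mathcal B\cap\Lambda'$ is a deformation retract of $\mathcal B\setminus SX$.
It is therefore enough to compare the compact pairs $(\Lambda,\Lambda')$ and $(\mathcal B,\mathcal B\cap\Lambda')$.
Equivalently, we must show that $H_c^*(\Lambda\setminus\mathcal B)\to H_c^*(\Lambda'\setminus\mathcal B)$ is an isomorphism.
Both spaces map properly onto $X\times X\setminus A$ by $c\mapsto(c(0),c(D))$.
The fibers are contractible, by straightening the two halves.
The Vietoris--Begle theorem gives the claim.
\end{proof}

Let $\mathcal U$ range over the invariant open neighborhoods of $SX$ in $\Lambda$.
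Then $\varinjlim H_{\mathbb T}^*(\mathcal U)=R$, and we define
\[R'=\varinjlim H_{\mathbb T}^*(\mathcal U\setminus SX).\]
By Lemma \ref{lem:ret}, $H_{\mathbb T}^*(\Lambda\setminus SX)=H^*(X)[e]$.
Let $u_+\in R'$ be the image of $u$.
Note that $u_+^{m+1}=0$.

\begin{lem}\label{lem:quad}
We have $R'=R\oplus R\eta$ with $\deg\eta=k-2$, where $\eta$ restricts to a generator of the reduced cohomology of a small sphere in a fiber of $F$.
Moreover, $u_+=a\pm e\eta$ for a lift $a\in R^k$ of $u$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:thom} and the Thom isomorphism for $F$, the $H^*(SX)$-module $H^*(\Lambda,\Lambda\setminus SX)$ is free on one generator of degree $k-1$.
Being of lowest degree, this generator lifts to an equivariant class $\theta$.
Comparing the spectral sequences of the Borel constructions gives $H_{\mathbb T}^*(\Lambda,\Lambda\setminus SX)=R\theta$.
Since $R$ vanishes in odd degrees, the sequence of the pair becomes
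\[0\to R\to R'\xrightarrow{\partial}R\theta\to0.\]
Choose $\eta$ with $\partial\eta=\theta$.
This proves the first statement.

Nonequivariantly, $u$ extends to the class $\ev^*u$ on $\Lambda$.
Hence $u_+=a+be\eta$, where $a$ lifts $u$ and $b$ is an integer.
Suppose that a prime $l$ divides $b$.
Then $u$ extends to a class in $H_{\mathbb T}^k(\Lambda;\mathbb Z/l)$.
The underlying ordinary class is $\ev^*u$, because $H^k(\Lambda,X;\mathbb Z/l)\cong H^1(SX;\mathbb Z/l)=0$.
Let $\mathbb S^{k-1}\subset\mathcal B$ consist of the loops with a given first half, and consider the action map $\mathbb T\times\mathbb S^{k-1}\to\Lambda$.
Every equivariant class of degree $k$ pulls back to zero, as $H^k(\mathbb S^{k-1};\mathbb Z/l)=0$.
But the composition with $\ev$ has degree $\pm1$ onto a line, so $\ev^*u$ does not pull back to zero.
Hence $b=\pm1$.
\end{proof}

\subsection{The upper bound}\label{sec:up}

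\begin{proof}[Proof of Proposition \ref{prop:up} for $k=2$]
The degree zero part of $R'$ consists of germs of locally constant integer functions and has rank two.
Hence $R'=R\times R$ as rings.
Write $u_+=(x,y)$.
Then $x$ and $y$ lift $u$, $x-y=\pm e$, and $x^{m+1}=y^{m+1}=0$.
The reversal of loops fixes $u_+$ and sends $e$ to $-e$.
Thus it exchanges the two factors of $R'$, and so exchanges $x$ and $y$.
It reverses the orientation of $\mathcal G$, since $e^{n-1}\neq0$ by \eqref{eq:wein}.
Consequently
\[\int x^my^{m-1}=-\int x^{m-1}y^m=:c,\]
and all other monomials of degree $2m-1$ vanish.
In the basis $x^iy^{m-1-i}$ of $R^{n-2}$, the matrix of the form \eqref{eq:det} is, up to the order of the columns, $\pm c$ times the Cartan matrix of type $A_m$.
The latter has determinant $m+1$, so $|c|=1$.
Expanding $(x-y)^{2m-1}$ gives $|\int e^{n-1}|=\binom{2m}m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:up} for $k=4$]
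The quadratic $R$-algebra $R'$ has a conjugation.
Let $u_-$ and $\bar\eta$ be the conjugates of $u_+$ and $\eta$, and put
\[z=e^2,\qquad\sigma=u_++u_-,\qquad\chi=\eta-\bar\eta.\]
The classes $z$, $\sigma$, $\chi^2$ belong to $R^4$, and $\sigma$ restricts to $2u$ on $SX$.
Since $H^2(SX)=0$, the restriction of $\chi$ to a small sphere bundle of $F$ is, up to sign, the Euler class of the vertical tangent bundle.
Thus $\chi^2$ restricts on $SX$ to $p_1(F)=2\lambda u=4u$, by Proposition \ref{prop:lambda}.
It follows that $\chi^2=2\sigma-qz$ for an integer $q$.
By Lemma \ref{lem:quad},
\begin{equation}\label{eq:disc}
(u_+-u_-)^2=z(2\sigma-qz).
\end{equation}
Through \eqref{eq:disc} we regard $h_j=h_j(u_+,u_-)$ as a binary form of degree $j$ in $z$ and $\sigma$.
From $u_\pm^{m+1}=0$ and $u_+-u_-=\pm e\chi$ we get $eh_m=0$, and then $eh_{m+1}=0$.

Define a functional on binary forms of degree $2m-1$ by $\Psi(f)=\int_{\mathcal G}ef(z,\sigma)$.
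It vanishes on the ideal $(h_m,h_{m+1})$, and we have to bound $\Psi(z^{2m-1})$.
Since $\sigma/2$ differs from a lift of $u$ by a rational multiple of $z$, \eqref{eq:det} says that
\begin{equation}\label{eq:gram}
\Gamma(\Psi):=\det\Big(\Psi\big(z^{i+j+1}(\sigma/2)^{2m-2-i-j}\big)\Big)_{0\le i,j<m}=\pm(m+1).
\end{equation}

We first show that $q\neq0$.
The largest homogeneous ideal annihilated by $\Psi$ is generated by two coprime forms whose degrees add up to $2m+1$ (\cite[Theorem 1.44]{IK}).
By \eqref{eq:gram}, the degrees are $m$ and $m+1$.
So $h_{m+1}$ is either coprime to $h_m$ or divisible by it.
If $q=0$, both forms are divisible by $\sigma$.
On the other hand, there is a point $(z,\sigma)$ at which $u_+/u_-$ is a primitive $(m+1)$-st root of unity, and there $h_m=0\neq h_{m+1}$.
Thus $q\neq0$.

For the moment let $q$ be any nonzero complex number.
Then $h_m$ and $h_{m+1}$ are coprime, since a common zero has $u_\pm=0$, and hence $\sigma=z=0$.
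The quotient by these two forms is therefore a Poincar\'e duality algebra with top degree $2m-1$.
We write down its top functional.
Let $\mu$ be the probability measure $(2\pi)^{-1}\sqrt{4-x^2}\,dx$ on $[-2,2]$.
Let $z_1,z_2$ be the roots of $qz^2-2xz+x^2-4$, and put
\[\Psi_q(f)=\int\frac{f(z_1,x)-f(z_2,x)}{z_1-z_2}\,d\mu(x).\]
At the points $(z_i,x)$ we have $u_+u_-=1$, so $h_j$ equals the monic Chebyshev polynomial $U_j(x)$.
These polynomials are orthonormal for $\mu$.
The divided difference of a form of degree $l$ is a polynomial in $x$ of degree less than $l$.
Hence $\Psi_q$ vanishes on $(h_m,h_{m+1})$.
Explicitly,
\begin{equation}\label{eq:mom}
\Psi_q(z^{l+1}\sigma^{2m-2-l})=\sum_{0\le j\le l/2}\binom{l-j}j\frac{2^{l-2j}}{q^{l-j}}\int x^{2m-2-2j}(4-x^2)^j\,d\mu.
\end{equation}
In particular $\Psi_q\neq0$, and $\Gamma(\Psi_q)$ is a polynomial in $1/q$ of degree at most $m(m-1)$.
It does not vanish for any $q\neq0$, since otherwise $z$ would divide $h_m$ by duality.
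It is therefore a monomial.
As all coefficients in \eqref{eq:mom} are positive, we obtain for $|q|\ge1$
\begin{equation}\label{eq:mono}
|\Gamma(\Psi_q)|\ge|q|^{-m(m-1)}|\Gamma(\Psi_1)|,\qquad|\Psi_q(z^{2m-1})|\le|q|^{1-m}\Psi_1(z^{2m-1}).
\end{equation}
For $q=1$ the roots are $x\mp2$, and
\[\Psi_1\Big(z^l\Big(\frac{\sigma-z}2\Big)^{2m-1-l}\Big)=-\frac12\int(x-2)^l\,d\mu.\]
In the basis $U_0,\dots,U_{m-1}$, the form $\int(2-x)fg\,d\mu$ is again the Cartan matrix of type $A_m$.
Hence $|\Gamma(\Psi_1)|=2^{-m}(m+1)$.

Now return to our integer $q\neq0$.
We have $\Psi=c\Psi_q$, and $|c|\le2|q|^{m-1}$ by \eqref{eq:gram} and \eqref{eq:mono}.
Therefore
\[\Big|\int_{\mathcal G}e^{n-1}\Big|\le2\Psi_1(z^{2m-1})=\int(2-x)^{2m-1}\,d\mu=\frac1{2m+1}\binom{4m}{2m}.\]
This is the third number in \eqref{eq:model}.
\end{proof}

\section{Rigidity}\label{sec:rig}

In this section we prove the opposite volume bound, examine its equality case, and deduce the main theorems.
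Lemma \ref{lem:kaz} and Proposition \ref{prop:comp} are the comparison argument of \cite{O}, adapted to a Lipschitz flow.

For a positive function $h$ on an interval and $s<t$, put
\[\mathcal L_h(s,t)=\log\int_s^th-\frac12\log h(s)-\frac12\log h(t).\]
We write $h\asymp h_0$ if $C^{-1}h_0\le h\le Ch_0$.
The following is a logarithmic form of Kazdan's inequality \cite[Appendix E]{Bes}.

\begin{lem}\label{lem:kaz}
Let $\rho\ge0$ be Lipschitz on $[0,l]$, with $\rho(0)=0$ and $\rho(l-r)=\rho(r)$.
If $h\asymp\sin^{-2}(\pi t/l)$ on $(0,l)$, then
\[\iint_{s<t}\rho(t-s)\Big(\mathcal L_h(s,t)-\log\Big(\frac l\pi\sin\frac{\pi(t-s)}l\Big)\Big)ds\,dt\ge0.\]
\end{lem}

\begin{proof}
We may take $l=\pi$.
Write $h=e^\varphi/\sin^2$ with $\varphi$ bounded.
By Jensen's inequality, the expression in parentheses is at least
\[\frac{\sin s\sin t}{\sin(t-s)}\int_s^t\frac{\varphi(x)}{\sin^2x}\,dx-\frac{\varphi(s)+\varphi(t)}2.\]
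Against $\rho$, the second term integrates to $\frac12\int\rho\int\varphi$.
The first integrates to $\int\varphi K/\sin^2$, where
\[K(x)=\int_0^x\int_x^\pi\rho(t-s)\frac{\sin s\sin t}{\sin(t-s)}\,dt\,ds.\]
The symmetry of $\rho$ gives
\[K'(x)=\sin x\int_0^\pi\rho(r)\frac{\sin(x+r)}{\sin r}\,dr=\sin x\cos x\int\rho.\]
Hence $K(x)=\frac12\sin^2x\int\rho$, and the two terms cancel.
\end{proof}

For almost every $v\in SX$, the maps $\phi_t$ have a symplectic differential at $v$ for a dense set of times.
Fix such a $v$.
As in Proposition \ref{prop:lin}, $\xi\mapsto\gamma_\xi(t)$ is then differentiable at $v$ for all $t$.
Thus the variation fields along $\gamma_v$ form a symplectic vector space of dimension $2n$.
Denote its form by $\omega$.
If $J(s)=0$, then (X3) gives, for a suitable sign of $\omega$,
\begin{equation}\label{eq:wron}
J(t)=(t-s)J'(s)+O((t-s)^2\|J\|),\qquad\omega(I,J)=\langle I(s),J'(s)\rangle.
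\end{equation}
This holds first for a dense set of $s$, with a uniform constant, and then for all $s$ by continuity.

Let $V$ be the subspace of fields normal to $\gamma_v$.
By \eqref{eq:wron}, it is the symplectic complement of the tangential fields.
Its elements are $\pi$-periodic by Theorem \ref{thm:closed}.
The subspaces $L_s=\{J\in V:J(s)=0\}$ are Lagrangian.
By (X2) and periodicity, $L_s\cap L_t=0$ unless $t-s\in D\mathbb Z$.
By Lemma \ref{lem:thick}, the $(2n-1)$-dimensional space of fields with $\langle J,\gamma_v'\rangle$ constant is mapped onto a tangent space of $A$ by $J\mapsto(J(s),J(s+D))$.
Hence
\begin{equation}\label{eq:mult}
\dim(L_s\cap L_{s+D})=k-1\qquad\text{for all }s.
\end{equation}
Let $f_v(s,t)$ be the absolute determinant of the map $J'(s)\mapsto J(t)$, where $J\in L_s$.
It is continuous and periodic, and it is symmetric by \eqref{eq:wron}.

\begin{prop}\label{prop:comp}
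We have $\iint_{[0,\pi]^2}\big(f_v(s,t)-w(t-s)\big)\,ds\,dt\ge0$, with equality only if $f_v(s,t)=w(t-s)$ everywhere.
\end{prop}

\begin{proof}
Choose symplectic coordinates $(q,p)$ on $V$ such that $L_0=\{q=0\}$ and $L_0\cap L_D$ is spanned by the first $k-1$ of the $p$-axes.
For $t\in(0,D)\cup(D,\pi)$, the space $L_t$ is the graph of a symmetric matrix $Z(t)$.
The field with coordinates $(q,p)$ takes the value $Y(t)(p-Z(t)q)$, where $Y(t)$ is the evaluation on $L_0$.
By \eqref{eq:wron}, the field $(q,Z(s)q)$ has derivative $-Y(s)^{-T}q$ at $s$.
It follows that
\begin{equation}\label{eq:Z}
Z'=(Y^TY)^{-1},\qquad f_v(s,t)=\frac{|\det(Z(t)-Z(s))|}{\sqrt{\det Z'(s)\det Z'(t)}}.
\end{equation}

Split the coordinates into blocks of sizes $k-1$ and $n-k$.
If one size is zero, the corresponding terms below are omitted.
Let $H$ be the second diagonal block of $Z$, and let $S$ be the Schur complement of $H'$ in $Z'$.
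By \eqref{eq:Z}, $S^{-1}$ is the Gram matrix of the first $k-1$ columns of $Y$.
Similarly, $(H')^{-1}$ is the Gram matrix of the remaining columns, after projecting them orthogonally to the first ones.
By \eqref{eq:wron}, the nonzero fields in $L_0$ vanish exactly to first order at $0$ and $\pi$.
At $D$ only those in $L_0\cap L_D$ vanish, again to first order, and their derivatives are orthogonal to the values of all fields in $L_0$.
Therefore
\begin{equation}\label{eq:asymp}
H'(t)\asymp I/\sin^2t,\qquad S(t)\asymp I/\sin^22t.
\end{equation}
Moreover, $H$ extends continuously across $D$.
Indeed, let $q,\tilde q$ lie in the second block, and choose $J=(\tilde q,\tilde p)\in L_D$.
Then
\[(\tilde p-Z(t)\tilde q)\cdot q=\langle J(t),Y(t)^{-T}q\rangle\to0\qquad(t\to D),\]
since $|Y(t)^{-T}q|^2=q\cdot H'(t)q$ is bounded near $D$.

Thus $H(t)-H(s)=\int_s^tH'$ is invertible for $s\neq t$.
Let $Q(s,t)$ be its Schur complement in $Z(t)-Z(s)$.
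Then $f_v=f_Hf_Q$, where
\[f_H=\frac{|\det(H(t)-H(s))|}{\sqrt{\det H'(s)\det H'(t)}},\qquad f_Q=\frac{|\det Q(s,t)|}{\sqrt{\det S(s)\det S(t)}}.\]
Put $h=(\det H')^{1/(n-k)}$.
Minkowski's determinant inequality gives $\log f_H\ge(n-k)\mathcal L_h$.
By \eqref{eq:asymp} and Lemma \ref{lem:kaz} with $\rho=w$,
\begin{equation}\label{eq:fH}
\iint_{[0,\pi]^2}w(t-s)\log\frac{f_H(s,t)}{|\sin(t-s)|^{n-k}}\,ds\,dt\ge0.
\end{equation}

Next, $Q$ extends by zero to $s=t$, and it vanishes for $|t-s|=D$ by \eqref{eq:mult}.
Differentiating the Schur complement gives $\partial_tQ=TZ'(t)T^T$ and $-\partial_sQ=TZ'(s)T^T$, where $T$ has the block form $(I\ \ *)$.
Among all matrices $TZ'T^T$ with $T$ of this form, $S$ is the smallest.
Hence $\partial_tQ\ge S(t)$ and $-\partial_sQ\ge S(s)$.
Let $0<s<t<D$ and $i,j\in\{0,1\}$.
Integrating from a zero of $Q$ in either variable, we get
\[Q(s+iD,t+jD)\ge\int_s^tS(x+lD)\,dx\qquad\text{for }l=i\text{ and }l=j.\]
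With $g_i(x)=(\det S(x+iD))^{1/(k-1)}$, this implies
\[\frac{2\log f_Q(s+iD,t+jD)}{k-1}\ge\log\int_s^tg_i+\log\int_s^tg_j-\log g_i(s)-\log g_j(t).\]
Multiply by $w(t-s+(j-i)D)$ and sum over $i$ and $j$.
Every row and column of these weights has sum $\rho(t-s)$, where $\rho(r)=w(r)+w(r+D)$.
So the right-hand side becomes $2\rho(t-s)(\mathcal L_{g_0}+\mathcal L_{g_1})$.
Lemma \ref{lem:kaz} on $(0,D)$ and the symmetry of $f_Q$ give
\begin{equation}\label{eq:fQ}
\iint_{[0,\pi]^2}w(t-s)\log\frac{f_Q(s,t)}{|\frac12\sin2(t-s)|^{k-1}}\,ds\,dt\ge0.
\end{equation}
Adding \eqref{eq:fH} and \eqref{eq:fQ}, we obtain $\iint w\log(f_v/w)\ge0$.
It remains to note that $f_v-w\ge w\log(f_v/w)$, with equality only where $f_v=w$.
\end{proof}

\begin{thm}\label{thm:lim}
If $X$ is not of Cayley type, then it is isometric to a CROSS.
\end{thm}

\begin{proof}
By (X2) and the area formula, $f_v(0,t)$ is almost everywhere the volume density in polar coordinates.
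The sets $\Ant(x)$ have measure zero.
The invariance of the Liouville measure and Proposition \ref{prop:comp} give
\[(\vol X)^2=\int_{SX}\int_0^Df_v(0,t)\,dt\,dv=\frac1{2\pi}\int_{SX}\iint_{[0,\pi]^2}f_v\,ds\,dt\,dv\ge V_0\vol X.\]
By Proposition \ref{prop:up}, equality holds.
Hence the polar density equals $w$ for almost every center, and by continuity for every center.
Thus each distance function $r=|x\,\cdot|$ satisfies
\[\Delta r=\beta(r),\qquad\beta=w'/w,\]
weakly on $\{0<r<D\}$.

We show that $X$ is smooth.
In distance coordinates $y^1,\dots,y^n$, any distance function $r$ with $0<r<D$ satisfies, almost everywhere,
\[g^{ij}\partial_i\partial_jr=\beta(r)-\sum_j\beta(y^j)\partial_jr,\qquad g^{ij}\partial_ir\,\partial_jr=1.\]
Suppose that $g\in C^{l,1/2}$ and that all such $r$ are $C^{l+1,1/2}$, as is true for $l=0$.
The first equation gives $r\in C^{l+2,1/2}$ by elliptic regularity (\cite[Theorem 9.19]{GT}).
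Near a given point, choose $n(n+1)/2$ distance functions such that the tensors $dr\otimes dr$ form a basis of the symmetric tensors.
The second equation then determines $g^{ij}$ and shows that $g\in C^{l+1,1/2}$.
By induction, the distance coordinates form a smooth atlas in which $g$ is smooth.

The universal cover of $X$ is now a compact simply connected harmonic manifold.
By Szab\'o's theorem \cite{Sz}, it is a CROSS.
If $X$ is not simply connected, the cover is a round sphere of degree two over $X$, and $X$ is the standard $\mathbb{RP}^n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:diff}, \ref{thm:lip}, and \ref{thm:horse}]
Suppose that one of the theorems fails for a sequence $M_i$ satisfying \eqref{eq:B} with $\varepsilon\to0$.
After rescaling, \eqref{eq:seq} holds.
Let $X$ be the limit of a subsequence as in Subsection \ref{sec:lim}.

The geodesic flows converge uniformly on bounded time intervals, and $\phi_\pi$ is the identity on $SX$.
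Hence the conclusion of Theorem \ref{thm:horse} holds for large $i$.

If $X$ is not of Cayley type, then it is a CROSS by Theorem \ref{thm:lim}.
Smoothing the $C^1$ diffeomorphisms $M_i\to X$ gives the conclusions of Theorems \ref{thm:diff} and \ref{thm:lip} for large $i$.

If $X$ is of Cayley type, then for large $i$ the manifold $M_i$ is a closed simply connected $16$-manifold with total integral homology $\mathbb Z^3$.
By \cite[Theorem A]{KS}, the diffeomorphism type of such a manifold is determined by the Pontryagin number $p_2^2$.
By Proposition \ref{prop:lambda}, this number is $36$, as for $\mathbb{OP}^2$.
Thus $M_i$ is diffeomorphic to $\mathbb{OP}^2$, and it is a counterexample to neither theorem.
This contradiction finishes the proof.
\end{proof}

\begin{thebibliography}{GKS}

\bibitem[AM]{AM}
U. Abresch and W. T. Meyer, \textit{Injectivity radius estimates and sphere theorems}, Comparison geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 1--47.

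\bibitem[Ad]{Ad}
J. F. Adams, \textit{On the non-existence of elements of Hopf invariant one}, Ann. of Math. 72 (1960), 20--104.

\bibitem[Ber]{Ber}
M. Berger, \textit{Sur les vari\'et\'es riemanniennes pinc\'ees juste au-dessous de $1/4$}, Ann. Inst. Fourier 33 (1983), 135--150.

\bibitem[Bes]{Bes}
A. L. Besse, \textit{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[D]{D}
O. Durumeric, \textit{Manifolds with almost equal diameter and injectivity radius}, J. Differential Geom. 19 (1984), 453--474.

\bibitem[F]{Fed}
H. Federer, \textit{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959), 418--491.

\bibitem[GT]{GT}
D. Gilbarg and N. S. Trudinger, \textit{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[GKS]{GKS}
V. M. Gol'dshtein, V. I. Kuz'minov, and I. A. Shvedov, \textit{Differential forms on Lipschitz manifolds}, Siberian Math. J. 23 (1982), 151--161.

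\bibitem[H]{H}
A. Hatcher, \textit{Algebraic topology}, Cambridge Univ. Press, 2002.

\bibitem[IK]{IK}
A. Iarrobino and V. Kanev, \textit{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem[KS]{KS}
L. Kramer and S. Stolz, \textit{A diffeomorphism classification of manifolds which are like projective planes}, J. Differential Geom. 77 (2007), 177--188.

\bibitem[L]{L}
A. Lytchak, \textit{A note on subsets of positive reach}, arXiv:2302.05157.

\bibitem[M]{Mc}
B. McKay, \textit{Summary of progress on the Blaschke conjecture}, arXiv:1309.1326.

\bibitem[O]{O}
OpenAI, \textit{The metric Blaschke theorem}, preprint, September 23, 2026, \url{https://github.com/openai/math}.

\bibitem[P]{P}
P. Petersen, \textit{Riemannian geometry}, 3rd ed., Springer, 2016.

\bibitem[R]{R}
A. G. Reznikov, \textit{The weak Blaschke conjecture for $\mathbb{CP}^n$}, Invent. Math. 117 (1994), 447--454.

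\bibitem[Sp]{Sp}
E. H. Spanier, \textit{Algebraic topology}, McGraw-Hill, 1966.

\bibitem[Sz]{Sz}
Z. I. Szab\'o, \textit{The Lichnerowicz conjecture on harmonic manifolds}, J. Differential Geom. 31 (1990), 1--28.

\bibitem[W]{W}
A. Weinstein, \textit{On the volume of manifolds all of whose geodesics are closed}, J. Differential Geom. 9 (1974), 513--517.

\bibitem[Y1]{Y1}
C. T. Yang, \textit{Odd-dimensional wiedersehen manifolds are spheres}, J. Differential Geom. 15 (1980), 91--96.

\bibitem[Y2]{Y2}
C. T. Yang, \textit{Any Blaschke manifold of the homotopy type of $\mathbb{CP}^n$ has the right volume}, Pacific J. Math. 151 (1991), 379--394.

\end{thebibliography}

\end{document}
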